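\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Dyes}{\mathcal{D}_{yes}}
\newcommand{\Dno}{\mathcal{D}_{no}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}

\title{Quantum monotonicity testing requires (almost) $n^{1/8}$ queries}
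\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a quantum algorithm needs $\tilde\Omega(n^{1/8})$ queries to distinguish monotone Boolean functions of $n$ variables from functions at constant distance from monotone. The best known quantum tester makes $\tilde O(n^{1/4})$ queries, so the complexity is polynomial in $n$, although its exponent remains open. The proof starts with a reduction from Lipschitz testing in dimension $\sqrt n$. The same reduction gives a classical lower bound of $\Omega(\min\{r\sqrt n,n\})$ for adaptive two-sided testing of functions with $r$ values. This is optimal up to logarithmic factors for every $r$.
\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

How many values of a function must be inspected to tell whether it is monotone? This question of Goldreich et al.~\cite{GGL00} has guided much of the work on property testing. A function $f:\zo^n\to\R$ is \emph{monotone} if $f(x)\le f(y)$ whenever $x\le y$ coordinatewise. It is \emph{$\epsilon$-far} from monotone if every monotone function differs from it on more than $\epsilon 2^n$ points. An \emph{$\epsilon$-tester} must do the following.
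\begin{quote}
\emph{After querying $f$, accept if $f$ is monotone and reject if $f$ is $\epsilon$-far from monotone, erring with probability at most $1/3$ in either case.}
\end{quote}

For Boolean functions, constant $\epsilon$ and classical algorithms, the exponent is known. Khot, Minzer and Safra~\cite{KMS18} gave a non-adaptive tester with $\tilde O(\sqrt n)$ queries. Chen, De, Servedio and Tan~\cite{CDST15} proved that non-adaptive testers need $\Omega(n^{1/2-c})$ queries for every $c>0$, and conjectured $\Omega(\sqrt n)$. Chen, Waingarten and Xie~\cite{CWX17} obtained $\tilde\Omega(\sqrt n)$. For adaptive testers the lower bound rose from $\tilde\Omega(n^{1/4})$~\cite{BB16} to $\tilde\Omega(n^{1/3})$~\cite{CWX17}, and recently to $\Omega(n^{1/2-c})$ with $\epsilon$ depending on $c$~\cite{CCC25}.

Much less is known when the tester may query $f$ in superposition. Belovs and Blais~\cite{BB15} gave a quantum tester with $\tilde O(n^{1/4})$ queries, and we know of no result in the literature that rules out an exponential speedup. (Naik~\cite{Nai26} proves lower bounds in the weaker model where the tester only receives copies of a state encoding $f$.) Our main result shows that the speedup is at most polynomial.

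\begin{theorem}\label{thm:main}
There is a constant $\kappa>0$ such that every quantum $\kappa$-tester for monotonicity of functions $f:\zo^n\to\zo$ makes $\Omega(n^{1/8}/\log^7 n)$ queries.
\end{theorem}

This falls short of the upper bound by a quadratic factor, and we do not determine the correct exponent. Our method extends to larger ranges, and for classical testers it is tight.

\begin{theorem}\label{thm:range}
There is a constant $\kappa>0$ such that the following holds for all $r\ge2$, with $d=\min\{r\sqrt n,n\}$. Every adaptive two-sided $\kappa$-tester for monotonicity of functions $f:\zo^n\to\{0,\dots,r-1\}$ makes
\begin{enumerate}
\item $\Omega(d)$ queries if it is classical, and
\item $\Omega(d^{1/4}/\log^7 n)$ queries if it is quantum.
\end{enumerate}
\end{theorem}

Part 1 matches the $\tilde O(d)$ upper bound of Black, Kalemaj and Raskhodnikova~\cite{BKR24}, who proved it optimal for non-adaptive one-sided testers. For general testers the known bounds were the Boolean one and $\Omega(\min\{r^2,n\})$~\cite{BBM12}. At $r=2$ we obtain the $\Omega(\sqrt n)$ bound conjectured in~\cite{CDST15}, with no logarithmic loss and against adaptive testers.

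\subsection{Previous work: why new hard instances are needed}

The hard instances of~\cite{CDST15} are regular linear threshold functions, which an adaptive classical algorithm can test with $O(\log n)$ queries~\cite{BB16}. The adaptive lower bounds use Talagrand's random DNFs~\cite{Tal96} to cut the cube into hidden pieces, and plant a secret decreasing variable in the pieces. In~\cite{CCC25} the exponent approaches $1/2$ because all pieces share \emph{one} secret variable. But that variable then has constant influence, and quantum Fourier sampling finds such a variable quickly.

A quantum lower bound therefore needs secrets that vary from place to place. Even then, one query can put the algorithm in a superposition over an entire piece, with the secret already recorded in its phases. So we cannot argue, as the classical proofs do, that the algorithm has never flipped the secret variable.

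\subsection{Our approach and techniques}

The proof has five ingredients.

\medskip\noindent\textbf{(1): From Lipschitz functions to monotone functions.}
Let $h:\zo^k\to\{-1,0,1\}$. If $h$ is Lipschitz then $|a|+h(a)$ is monotone, and thresholding it gives a monotone Boolean function. This function depends on $h$ in only two layers of the cube. We pack exponentially many copies of these two layers into a constant fraction of $\zo^n$, with $n\approx k^2$. The packing is a variant of Talagrand's construction in which terms are replaced by threshold functions. It can be made public, since all the hardness lies in $h$. The classical bound then follows from set disjointness, as in~\cite{BBM12,JR13}.

\medskip\noindent\textbf{(2): Many Gaussian fields, each with its own secret.}
For the quantum bound we take polynomially many independent, slowly varying Gaussian fields on $\zo^k$. A field is visible only on the sparse set where it is large, and there $h$ reports its sign. In the no-distribution each field is multiplied by $(-1)^{a_s}$ for its own secret coordinate $s$. It is easy to find some field, but hard to find the same field twice. A similar scarcity of copies underlies the quantum money scheme of~\cite{AC12}.

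\medskip\noindent\textbf{(3): Reading the secret sign from the oracle's state.}
We purify the oracle, in the spirit of Zhandry's compressed oracles~\cite{Zha19}. A query at $a$ then creates and destroys ``particles,'' each holding a blurred record of $a$. A particle cannot reveal all of $a$. Nevertheless, for a uniformly random $s$ there is an isometry that approximately multiplies it by $(-1)^{a_s}$. This lets us convert a run on the yes-distribution into a run on the no-distribution, with error $\tilde O(\sqrt{D/k})$ per query when the particles are within distance $D$ of each other.

\medskip\noindent\textbf{(4): Bounding the spread of the particles.}
We measure the distance between two particles by the number of coordinates on which they are antisymmetric. A query can hardly see a field unless one of its particles is already at the query point, or the field is new. It follows that $\sqrt D$ grows by at most a polylogarithmic amount per query.

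\medskip\noindent\textbf{(5): Combining the fields.}
A tensorization lemma shows that the errors do not add up over the fields. A hybrid argument in the style of~\cite{BBBV97,Amb02} then bounds the advantage of $q$ queries by $\tilde O(q/k^{1/4})$.

\subsection{Organization}

Section~\ref{sec:red} gives the reduction, and Section~\ref{sec:warm} derives the classical bound as a warmup. Section~\ref{sec:dist} defines the hard distributions for quantum testers. Section~\ref{sec:one} analyzes a single field and Section~\ref{sec:many} passes to many fields. Section~\ref{sec:together} completes the proofs.

\section{Preliminaries}

We write $|x|$ for Hamming weight and $e_j$ for the $j$th unit vector, and we assume throughout that $n$ and $k$ are large. A quantum query to $f$ is the unitary $\ket{x,y}\mapsto\ket{x,y+f(x)}$, where the range is identified with a cyclic group. Inverse and controlled queries are allowed. For positive operators, $A\precsim A'$ means that $A\preceq k^CA'$ as quadratic forms, for an absolute constant $C$. We use the \emph{pinching inequality}: if $A\succeq0$ and $P_1,\dots,P_m$ are mutually orthogonal projectors with sum $P$, then $PAP\preceq m\sum_iP_iAP_i$.

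Let $g$ be a standard Gaussian vector in a finite-dimensional Euclidean space $\cK$, and let $\cF(\cK)$ be the space of square-integrable complex functions of $g$. The Hermite decomposition identifies $\cF(\cK)$ with $\bigoplus_{N\ge0}\mathrm{Sym}^N\cK$, where $\cK$ is complexified. The $N$ tensor factors are called \emph{particles}, and the summand $N=0$ of constant functions is the \emph{vacuum}. The operator $\sN$ multiplies the $N$th summand by $N$. We write $A_i$ for an operator $A$ applied to particle $i$, and $A_{ii'}$ for a two-particle operator. The following facts are standard; see~\cite{Jan97}.
\begin{enumerate}
\item[(F1)] The reflection $(\sS\psi)(g)=\psi(-g)$ equals $(-1)^{\sN}$.
\item[(F2)] Let $E\subseteq\cK$ be a real subspace with projector $P$. Then $\cF(\cK)=\cF(E)\otimes\cF(E^\perp)$. Multiplication by a function of $Pg$ acts on the first factor. So does $\sN_E=\sum_iP_i$, which measures the Hermite degree in $Pg$. Operators that involve only the particles in $E^\perp$ act on the second factor.
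\item[(F3)] $\langle\psi,\sN_E\psi\rangle=\E\|\nabla_E\psi\|^2$ and $\langle\psi,\sN_E(\sN_E-1)\psi\rangle=\E\|\nabla_E^2\psi\|_{\mathrm{HS}}^2$.
\end{enumerate}

\section{From Lipschitz functions to monotone functions}\label{sec:red}

Let $h:\zo^k\to\{-1,0,1\}$. A \emph{cliff} is a pair $(a,a\oplus e_j)$ with $h(a)=1$ and $h(a\oplus e_j)=-1$. Thus $h$ is $1$-Lipschitz exactly when it has no cliff. Let $\mu(h)2^k$ be the maximum number of vertex-disjoint cliffs.

\begin{proposition}\label{prop:red}
There are constants $c_0,c_1>0$ with the following property. For $2\le r\le c_0\sqrt n$ and $k=2r\lfloor\sqrt n\rfloor$, there is a random map taking $h$ to a function $f_h:\zo^n\to\{0,\dots,r-1\}$ such that:
\begin{enumerate}
\item $f_h(x)$ is determined by the value of $h$ at one point, which does not depend on $h$;
\item if $h$ is Lipschitz then $f_h$ is monotone;
\item the expected distance of $f_h$ from monotone is at least $c_1\mu(h)$.
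\end{enumerate}
\end{proposition}

\begin{proof}
Let $m=\lfloor\sqrt n\rfloor$, $\theta=(r+1)m$ and $\rho=\Pr[\Bin(k,1/2)=\theta]$. We first claim that if $|\xi-1/2|\le2/\sqrt n$ and $Y\sim\Bin(k,\xi)$, then
\begin{equation}\label{eq:bin}
\Pr[\theta\le Y\le\theta+r-2]=\Omega(r\rho)\qquad\text{and}\qquad\Pr[Y\ge\theta]=O(r\rho).
\end{equation}
Put $\delta=2\xi-1$. Then $\Pr[Y=\theta]/\rho=(1-\delta^2)^{k-\theta}(1+\delta)^{2m}=\Theta(1)$. The ratio $\Pr[Y=y+1]/\Pr[Y=y]$ equals $\frac{k-y}{y+1}\cdot\frac{1+\delta}{1-\delta}$. It decreases with $y$, and for $\theta\le y<\theta+r$ it is $\frac{r-1}{r+1}(1\pm O(c_0/r))$. This gives (\ref{eq:bin}) when $c_0$ is small.

Let $\ell=\lfloor c_2/(r\rho)\rfloor$, where the constant $c_2$ is chosen so that $\ell\Pr[Y\ge\theta]\le1/2$ for all such $\xi$. Since $r\rho=O(r/\sqrt k)=O(\sqrt{c_0})$, we have $\ell r\rho=\Omega(1)$ when $c_0$ is small.

\emph{The map.} Draw tuples $A_1,\dots,A_\ell\in[n]^k$ and shifts $w_1,\dots,w_\ell\in\zo^k$, uniformly and independently. Let $x_{A_i}\in\zo^k$ list the bits of $x$ at the entries of $A_i$, and put
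\[
\Lambda_i(x)=\max\{0,|x_{A_i}|-\theta+1\},\qquad\Lambda(x)=\sum_i\Lambda_i(x).
\]
Call $i$ \emph{active} at $x$ if $\Lambda_i(x)>0$. If exactly one index $i$ is active, let $H(x)=h(x_{A_i}\oplus w_i)$. Otherwise let $H(x)=0$. Define $f_h(x)$ to be $\Lambda(x)+H(x)-1$, truncated to $[0,r-1]$. Item 1 is immediate.

\emph{Monotonicity.} Let $h$ be Lipschitz and $x\le y$. Every index active at $x$ is active at $y$. If the same single index $i$ is active at both, then $|H(y)-H(x)|\le|y_{A_i}|-|x_{A_i}|=\Lambda(y)-\Lambda(x)$. If the active sets are equal but not singletons, then $H(x)=H(y)=0$. If they differ, then $\Lambda(y)\ge\Lambda(x)+1$ and at most one of $H(x),H(y)$ is nonzero. In every case $f_h(x)\le f_h(y)$.

\emph{Distance.} Fix a family of $\mu(h)2^k$ disjoint cliffs. Call $x$ \emph{good} if, for some $i$ and some cliff $(a,a\oplus e_j)$ in the family:
\begin{itemize}
\item[(a)] $1\le\Lambda_i(x)\le r-1$ and $x_{A_i}\oplus w_i=a$;
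\item[(b)] the $j$th entry $v$ of $A_i$ occurs only once in $A_i$, and $x_v=0$;
\item[(c)] no other index is active at $x'=x+e_v$.
\end{itemize}
Then $f_h(x)=\Lambda(x)$ and $f_h(x')=\Lambda(x)-1$, so the pair $(x,x')$ violates monotonicity. These pairs are disjoint. Indeed $H(x)=1$, $H(x')=-1$, and either point determines $i$, the cliff and $v$.

At least $3/4$ of all points $x$ satisfy $||x|-n/2|\le\sqrt n$. Fix such an $x$, an index $i$ and a cliff. By (\ref{eq:bin}), condition (a) holds with probability $\Omega(r\rho)2^{-k}$. Given (a), at least a fifth of the bits of $x_{A_i}$ are zero and their positions are uniformly random, so $x_v=0$ with probability at least $1/5$. The entry $v$ is then repeated with probability $O(k/n)\le1/2$. Given (a) and (b), condition (c) holds with probability at least $1/2$ by the choice of $\ell$. For different indices and cliffs these events are disjoint. Hence $x$ is good with probability $\Omega(\ell r\rho\,\mu(h))=\Omega(\mu(h))$.
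\end{proof}

\begin{corollary}\label{cor:red}
For every $\mu_0>0$ there is $\kappa>0$ such that, for $r$ and $k$ as above, a $q$-query $\kappa$-tester for monotonicity yields an $O(q)$-query algorithm on $h$ (classical if the tester is) that
\begin{itemize}
\item rejects every Lipschitz $h$ with probability at most $\kappa/4$, and
\item rejects a random $h$ satisfying $\E\mu(h)\ge\mu_0$ with probability at least $\kappa/2$.
\end{itemize}
\end{corollary}

\begin{proof}
Take $\kappa=c_1\mu_0/2$. Reduce the tester's error to $\kappa/4$ by repetition and run it on $f_h$. Each query costs at most two queries to $h$. In the second case the expected distance is at least $2\kappa$, so $f_h$ is $\kappa$-far with probability at least $\kappa$.
\end{proof}

A tester for range size $r$ is also a tester for any smaller range. So it suffices to prove Theorem~\ref{thm:range} for $r\le c_0\sqrt n$, where $k=\Theta(d)$.

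\section{Warmup: the classical lower bound}\label{sec:warm}

In the set disjointness problem, Alice holds $S\subseteq[k]$, Bob holds $T\subseteq[k]$, and they must decide whether $S\cap T=\emptyset$. Any bounded-error protocol with public randomness exchanges $\Omega(k)$ bits~\cite{KS92}.

\begin{proof}[Proof of Theorem~\ref{thm:range}, part 1]
For a public random bit $b$, let
\[
h(a)=\cos\Big(\frac\pi2\Big(b+\sum_{j\in S}a_j+\sum_{j\in T}a_j\Big)\Big)\in\{-1,0,1\}.
\]
If $S\cap T=\emptyset$, the integer in parentheses changes by at most $1$ along an edge, so $h$ is Lipschitz. If $j\in S\cap T$, it changes by $2$ along every edge in direction $j$. Each such edge is a cliff, in one of its orientations, for one of the two values of $b$. Hence $\E\mu(h)\ge1/4$.

The players can evaluate $h(a)$ by exchanging their sums modulo $4$. By Corollary~\ref{cor:red} and constantly many repetitions, a $q$-query tester gives a protocol with $O(q)$ bits. So $q=\Omega(k)$.
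\end{proof}

This $h$ is useless against quantum algorithms, which can learn a linear function modulo $4$ by Fourier sampling. We now build one that is hard for them.

\section{The $\Dyes$ and $\Dno$ distributions}\label{sec:dist}

Set
\[
t=\sqrt{8\ln k},\qquad\tau=\Pr[|\mathcal N(0,1)|>t],\qquad M=\lfloor1/(4\tau)\rfloor,\qquad p=1/\ln^3k.
\]
Then $k^{-5}\le\tau\le k^{-4}$. For a bit $b$ let $\phi(b)=(\sqrt{1-p},(-1)^b\sqrt p)\in\R^2$. For $a\in\zo^k$ let
\[
\phi_a=\phi(a_1)\otimes\cdots\otimes\phi(a_k)\in\cK=(\R^2)^{\otimes k}.
\]
A \emph{field} is the function $G(a)=\langle g,\phi_a\rangle$, where $g$ is a standard Gaussian vector in $\cK$. Each value is standard normal, and values at Hamming distance $j$ have correlation $(1-2p)^j$.

Fix a smooth $\chi:\R\to[0,\pi/2]$ that equals $0$ on $(-\infty,0]$ and $\pi/2$ on $[1,\infty)$. For a point $a$, put $u=t(|G(a)|-t)$ and
\[
\alpha=\chi(u),\qquad\beta=\chi(u-3)\prod_{j=1}^k\cos\chi\big(t\,|G(a\oplus e_j)-G(a)|-1\big).
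\]
Given $g$, the field labels the points independently. The \emph{label} of $a$ is
\[
\bot\ \text{ w.p. }\cos^2\alpha,\qquad0\ \text{ w.p. }\sin^2\alpha\cos^2\beta,\qquad\sign\,G(a)\ \text{ w.p. }\sin^2\alpha\sin^2\beta.
\]
In particular the label is $\bot$ whenever $|G(a)|\le t$. The random rounding serves only to make queries smooth in $g$.

To draw $h\sim\Dyes$, take $M$ independent labeled fields. If exactly one of them gives $a$ a label other than $\bot$, let $h(a)$ be that label. Otherwise let $h(a)=0$.

To draw $h\sim\Dno$, also choose independent uniform secrets $s_1,\dots,s_M\in[k]$. Whenever field $i$ gives a point $a$ the label $\pm1$, multiply that label by $(-1)^{a_{s_i}}$. Then define $h$ by the same rule.

\begin{lemma}\label{lem:dist}
A function $h\sim\Dyes$ is Lipschitz with probability $1$. For $h\sim\Dno$ we have $\E\mu(h)=\Omega(1)$.
\end{lemma}

\begin{proof}
Let $h\sim\Dyes$, and suppose that $h(a)=1$ because of the field $G$. Then $\beta>0$, so $G(a)>t+3/t$ and every neighbor $a'$ has $G(a')>t+1/t$. This field therefore labels $a'$ by $0$ or $1$, and $h(a')\ne-1$.

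Now let $h\sim\Dno$. Fix $a$ and $i$, and put $a'=a\oplus e_{s_i}$. With probability $\Omega(\tau)$ we have $G_i(a)\in[t+5/t,t+6/t]$. Condition on such a value. The increment of $G_i$ along an edge that meets $a$ or $a'$ is then Gaussian, with mean $O(pt)$ and variance at most $4p$. With probability $1-o(1)$, all these increments are at most $1/t$ in absolute value. In that case $\alpha=\beta=\pi/2$ at both points. Independently, with probability at least $1-2M\tau\ge1/2$, all other fields are at most $t$ in absolute value at both points. When all this happens, $\{h(a),h(a')\}=\{1,-1\}$.

Distinct cliffs of this kind are disjoint, because an endpoint determines $i$ and hence the direction. Summing over $a$ and $i$ gives $\E\mu(h)=\Omega(M\tau)=\Omega(1)$.
\end{proof}

\section{A single field}\label{sec:one}

\subsection{The purified oracle}

Give each point $a$ a \emph{cell} $\C^4$ with basis indexed by the labels. Let $\cH$ be the tensor product of $\cF(\cK)$ with all the cells. Let $R_a(g)$ be the unitary on cell $a$ that first rotates $\ket\bot$ towards $\ket0$ by the angle $\alpha$, and then rotates $\ket0$ towards $\ket{\sign\,G(a)}$ by the angle $\beta$.

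The vector $g\mapsto\bigotimes_aR_a(g)\ket\bot$ in $\cH$ is a purification of the labeled field, with the label of $a$ stored in cell $a$. Undoing all the rotations is a unitary change of basis. After it, the initial state is $\Omega=1\otimes\ket{\bot\cdots\bot}$, and the event that $a$ has label $x$ is the projector
\[
\pi_a^x=R_a^*\,\ket x\bra x_a\,R_a.
\]
Negating the label of $a$ is the same as generating it from $-g$. So a field of $\Dno$ is described by
\[
\cH'=\C^k\otimes\cH,\qquad\Omega'=\frac1{\sqrt k}\sum_s\ket s\otimes\Omega,\qquad\pi'^x_a=\sum_s\ket s\bra s\otimes\sS^{a_s}\pi_a^x\sS^{a_s}.
\]
Operators on $\cF(\cK)$ act on $\cH$ and $\cH'$ by tensoring with the identity. ``Vacuum'' refers to this factor only.

For a contraction $A$, define the norm
\[
|\psi|_A=\big((1+1/M)\|\psi\|^2-\|A\psi\|^2\big)^{1/2}.
\]
The goal of this section is the following.

\begin{proposition}\label{prop:one}
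There is a contraction $U:\cH\to\cH'$ with $U\Omega=\Omega'$ such that for every point $a$ and label $x$, the operator $C=\pi'^x_aU-U\pi_a^x$ satisfies
\[
\|C\psi\|\le\eta\,|\psi|_U\quad\text{and}\quad\|C^*\varphi\|\le\eta\,|\varphi|_{U^*}\qquad\text{for all }\psi,\varphi,
\]
where $\eta=O(k^{-1/4}\log^7k)$.
\end{proposition}

Fix $a$ and $x$ for the rest of the section. The operators $B,W,F,V$ from which we build $U$ will not depend on them.

Complete each $\phi(a_j)$ to an orthonormal basis $\{\phi(a_j),\phi^\perp(a_j)\}$ of $\R^2$, and consider the product basis of $\cK$. A \emph{defect} of a basis vector is a factor equal to $\phi^\perp(a_j)$. Let $\sd$ be the operator on $\cK$ that counts defects. Let $E$ be the span of the $k+1$ basis vectors with at most one defect, with projector $P$, and let $Q=1-P$. Let $\sH$ be the projector onto $\sN_E\ge1$.

Write $Z=\pi_a^x-\ket x\bra x_a$ and $Z'=\pi'^x_a-\ket x\bra x_a$. The space $E$ contains $\phi_a$ and every $\phi_{a\oplus e_j}$, so $Z$ is multiplication by a Hermitian-matrix-valued function of $Pg$. This function has norm at most $1$, has first and second derivatives bounded by $k^{O(1)}$, and vanishes where $|G(a)|\le t$. It follows that
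\begin{equation}\label{eq:rare}
\|Z(1-\sH)\|\le\sqrt\tau,\qquad\text{and}\qquad\|Z\psi\|=O(t\sqrt\tau)\|\psi\|\ \text{ if $\psi$ is supported on }\sN_E\le1.
\end{equation}
For the first bound, a vector with $\sN_E=0$ does not depend on $G(a)$. For the second, $\psi$ is affine in $G(a)$, and $\E[(1+G(a)^2)\mathbf1_{|G(a)|>t}]=O(t^2\tau)$.

The operator $Z'$ is block diagonal with blocks $Z$ and $\sS Z\sS$. So (\ref{eq:rare}) and the estimates of the next subsection hold for $Z'$ as well.

\subsection{The spread of the particles}

Let $\Sigma$ be the projector onto the antisymmetric line in $\C^2\otimes\C^2$. On two particles, let $\Sigma_j$ act on their $j$th factors. These projectors commute. Put
\[
D=\sum_{j=1}^k\Sigma_j,\qquad Y=e^{\sqrt D},\qquad X=e^{\sqrt{\sd/2}}.
\]
The first two operators do not depend on $a$. The next lemma says that when one particle is at $a$, the operator $D$ is about half the number of defects of the other.

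\begin{lemma}\label{lem:two}
$(P\otimes1)Y(P\otimes1)\precsim P\otimes X\precsim Y$, and $(Q\otimes Q)Y(Q\otimes Q)\precsim Y$.
\end{lemma}

\begin{proof}
For any orthonormal basis $\{v,v'\}$ of $\C^2$, compressing the first factor of $\Sigma$ to $v$ gives $\frac12\ket{v'}\bra{v'}$. The joint spectral projectors of the $\Sigma_j$ are tensor products over $j$. So if $e$ is a basis vector of $E$ and $y$ is any function, then $(\bra e\otimes1)\,y(D)\,(\ket e\otimes1)$ is diagonal in the product basis. Its entry at a basis vector with $z$ defects is $\E\,y(b)$, where $b\sim\Bin(z',1/2)$ and $z'$ is the number of factors in which that vector differs from $e$. Note that $|z'-z|\le1$.

For $z'>0$ we have $|\sqrt b-\sqrt{z'/2}|\le|b-z'/2|/\sqrt{z'/2}$. Hoeffding's lemma thus gives $\E\,e^{\pm\sqrt b}=O(e^{\pm\sqrt{z/2}})$, which also holds trivially for $z'=0$. By pinching over the $k+1$ choices of $e$,
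\[
(P\otimes1)\,Y^{\pm1}\,(P\otimes1)\precsim P\otimes X^{\pm1}.
\]
The plus sign is the first claim. The minus sign says that $\|Y^{-1/2}(P\otimes X^{1/2})\|\le k^{O(1)}$, and taking adjoints gives $P\otimes X\precsim Y$.

Together these show that $P\otimes1$ has operator norm $k^{O(1)}$ with respect to the norm $\|Y^{1/2}\cdot\|$. By symmetry so does $1\otimes P$, and hence so does $Q\otimes Q$. This is the last claim.
\end{proof}

Our potential is
\[
B=1+\sN+\sum_{i<i'}Y_{ii'}.
\]
We compare it with an operator adapted to the point $a$. Let
\[
X_{\rm out}=\sum_i(QX)_i,\qquad Y_{\rm out}=\sum_{i<i'}Q_iQ_{i'}Y_{ii'}Q_iQ_{i'},\qquad B_a=Y_{\rm out}+(\sN_E+1)X_{\rm out}+(\sN_E+1)^2.
\]
By (F2), $X_{\rm out}$ and $Y_{\rm out}$ act on $\cF(E^\perp)$. So they commute with $Z$, $\sN_E$ and $\sH$.

\begin{lemma}\label{lem:B}
$B\precsim B_a$, \ $\sH B_a\precsim B$, \ and \ $ZB_aZ\precsim B_a$.
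\end{lemma}

\begin{proof}
Pinch each $Y_{ii'}$ according to whether each of the two particles lies in $E$ or $E^\perp$. By Lemma~\ref{lem:two}, $\sum_{i<i'}Y_{ii'}\precsim Y_{\rm out}+\sN_EX_{\rm out}+\sN_E^2$. Also $\sN\preceq\sN_E+X_{\rm out}$. This proves the first claim.

For the second, $\sH B_a\preceq Y_{\rm out}+2\sN_EX_{\rm out}+(\sN+1)^2$. The first two terms are $\precsim B$ by Lemma~\ref{lem:two}, since $\sN_EX_{\rm out}=\sum_{i\ne i'}P_i(QX)_{i'}$. The last term is $\precsim B$ because $Y\succeq1$.

For the third, (F3) and the product rule give $Z(\sN_E+1)^jZ\precsim(\sN_E+1)^j$ for $j=0,1,2$.
\end{proof}

Let $L=\ln^2k$ and $K=\lceil k^{1/4}\rceil$, and define
\[
W=\min\big\{\lceil(\ln B)/L\rceil,\,K\big\},\qquad F=1-W^2/K^2,\qquad\|\psi\|_W=\|W\psi\|+M^{-1/2}\|\psi\|.
\]
The operator $W$ takes values in $\{0,\dots,K\}$, and its kernel is exactly the vacuum. Also let $\sm=\max\{1,\max_i\sd_i\}$, with $\sm=1$ on the vacuum. Particles in $E$ have at most one defect, so $\sm$ acts on $\cF(E^\perp)$ and commutes with $Z$ and $\sH$.

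\begin{lemma}\label{lem:W}
\begin{enumerate}
\item[(a)] $\|[F,Z]\psi\|=O(K^{-2})\|\psi\|_W$ for all $\psi$.
\item[(b)] If $\psi$ is supported on $W<K$, then $\|\sm^{1/2}\sH\psi\|=O(\log^{5/2}k)\|W\psi\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Pi_b$ project onto $W=b$, and let $b'\ge b+2$. We have $B\preceq e^{bL}$ on the range of $\Pi_b$ and $B\succeq e^{(b+1)L}$ on the range of $\Pi_{b'}$. Lemma~\ref{lem:B} gives $(Z\sH)^*B(Z\sH)\precsim B$, so
\[
\|\Pi_{b'}Z\sH\Pi_b\|\le k^{O(1)}e^{-L/2}=k^{-\omega(1)}.
\]
With (\ref{eq:rare}) this gives $\|\Pi_{b'}Z\Pi_b\|=O(k^{-2})$. Since $Z$ is Hermitian, the same bound holds when $b'\le b-2$. On the vacuum $B_a$ is the identity, so $ZBZ\precsim B_a$ gives the stronger bound $\|\Pi_{b'}Z\Pi_0\|=k^{-\omega(1)}$ for $b'\ge2$.

Now expand
\[
[F,Z]=K^{-2}\sum_{b,b'}(b^2-b'^2)\,\Pi_{b'}Z\Pi_b.
\]
If $\psi$ is in the vacuum, then $\|[F,Z]\psi\|\le(K^{-2}\sqrt\tau+k^{-\omega(1)})\|\psi\|=O(K^{-2}M^{-1/2})\|\psi\|$. If $\psi$ is orthogonal to the vacuum, then $\|\psi\|\le\|W\psi\|$. The terms with $|b'-b|\ge2$ contribute $O(K^2k^{-2})\|\psi\|=O(K^{-2})\|W\psi\|$. The terms with $b'=b+1$ have orthogonal ranges and coefficients at most $3b/K^2$ in absolute value, so they contribute $O(K^{-2})\|W\psi\|$. The same holds for $b'=b-1$.

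(b) We have $e^{\sqrt{\sm/2}}\preceq3+X_{\rm out}\preceq3B_a$, so $\sH e^{\sqrt{\sm/2}}\precsim B$. Let $\psi_j$ be the component of $\psi$ with $2^{j-1}<W\le2^j$, for $j\ge0$. Then $B\preceq e^{2^jL}$ on this component. Hence the part of $\sH\psi_j$ on which $\sqrt{\sm/2}>(2^j+1)L$ has norm $k^{-\omega(1)}\|\psi_j\|$. As $\sm\preceq k$, we get
\[
\|\sm^{1/2}\sH\psi_j\|=O(2^jL)\|\psi_j\|=O(L)\|W\psi_j\|.
\]
There are $O(\log k)$ components, and $\sH$ annihilates the vacuum. Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Reading the secret sign from a particle}

Consider the isometry
\[
V_a=\frac1{\sqrt k}\sum_s\ket s\otimes\sS^{a_s}:\cH\to\cH'.
\]
It satisfies $Z'V_a=V_aZ$ exactly, but it depends on $a$. We approximate it by one operator that serves for all points. The matrix
\[
\Theta=\begin{pmatrix}0&\sqrt{(1-p)/p}\\ \sqrt{p/(1-p)}&0\end{pmatrix}
\]
satisfies $\Theta\phi(b)=(-1)^b\phi(b)$ for both bits $b$. Let $\Theta^{(s)}$ apply it to the $s$th factor of $\cK$, and define maps $\cK\to\C^k\otimes\cK$ by
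\[
J_0=\frac1{\sqrt k}\sum_s\ket s\otimes\Theta^{(s)},\qquad J=J_0\nu^{-1/2}\ \text{ where }\nu=J_0^*J_0,\qquad I_a=\frac1{\sqrt k}\sum_s(-1)^{a_s}\ket s\otimes1.
\]
Since $p\preceq\Theta^*\Theta\preceq1/p$, we have $p\preceq\nu\preceq1/p$. Both $J$ and $I_a$ are isometries.

Define $V:\cH\to\cH'$ as follows. On $N$ particles with $N$ even, let $V=\frac1{\sqrt k}\sum_s\ket s\otimes1$. With $N$ odd, let $V=\frac1N\sum_iJ_i$, which preserves symmetry. Each piece is an average of isometries, so $V$ is a contraction. By (F1), the difference $\cE=V-V_a$ is $0$ for even $N$ and $\frac1N\sum_i(J-I_a)_i$ for odd $N$.

\begin{lemma}\label{lem:E}
For some $\sigma=O(p^{-3/2}k^{-1/2})$ we have $\|\cE\psi\|\le\sigma\|\sm^{1/2}\psi\|$ and $\|\cE^*\varphi\|\le\sigma\|\sm^{1/2}\varphi\|$ for all $\psi,\varphi$.
\end{lemma}

\begin{proof}
Call a one-particle operator $A$ \emph{$\gamma$-small} if $\|Av\|\le\gamma\|(\sd+1)^{1/2}v\|$ for all $v$. Since $\sd_i+1\preceq2\sm$, it suffices to show that $J-I_a$ and its adjoint are $O(p^{-3/2}k^{-1/2})$-small.

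Let $\Delta=J_0-I_a$. The matrix $\Theta-(-1)^{a_s}$ annihilates $\phi(a_s)$, so it has the form $\ket w\bra{\phi^\perp(a_s)}$ with $\|w\|\le2p^{-1/2}$. Splitting $w$ along $\phi^\perp(a_s)$ and $\phi(a_s)$ writes $\Delta$ as a sum of two operators. One preserves $\sd$ and the other lowers it by $1$. Each has norm at most $2\sqrt{z/(pk)}$ on the eigenspace $\sd=z$. Hence $\Delta$ and $\Delta^*$ are both $O((pk)^{-1/2})$-small.

Next, $\nu-1=J_0^*\Delta+\Delta^*I_a$. Since $\|J_0\|\le p^{-1/2}$ and $I_a$ commutes with $\sd$, this operator is $O(p^{-1}k^{-1/2})$-small. So is $1-\nu^{1/2}$, because $|1-\sqrt y|\le|1-y|$ for $y\ge0$. The claim now follows from the identities
\[
J-I_a=\Delta+J(1-\nu^{1/2}),\qquad J^*-I_a^*=\nu^{-1/2}\big(\Delta^*+(1-\nu^{1/2})I_a^*\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:V}
If $\psi$ is supported on $W<K$, then $\|(Z'V-VZ)\psi\|=O(k^{-1/2}\log^7k)\|\psi\|_W$. The same bound holds for the adjoint of $Z'V-VZ$.
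\end{lemma}

\begin{proof}
We have $Z'V-VZ=Z'\cE-\cE Z$ and $\|\cE\|\le2$. If $\psi$ is in the vacuum, then $\cE\psi=0$, and $\sm=1$ on $Z\psi$. So the norm is at most $\sigma\|Z\psi\|\le\sigma\sqrt\tau\|\psi\|$, which suffices.

Let $\psi$ be orthogonal to the vacuum, and split it as $\sH\psi+(1-\sH)\psi$. Since $\sm$ commutes with $Z$, Lemmas~\ref{lem:E} and~\ref{lem:W}(b) give
\[
\|(Z'\cE-\cE Z)\sH\psi\|\le2\sigma\|\sm^{1/2}\sH\psi\|=O(k^{-1/2}\log^7k)\|W\psi\|.
\]
Each term of $\cE$ acts on one particle, so $\cE(1-\sH)\psi$ is supported on $\sN_E\le1$. By (\ref{eq:rare}),
\[
\|(Z'\cE-\cE Z)(1-\sH)\psi\|=O(t\sqrt\tau)\|\psi\|=O(k^{-1/2})\|W\psi\|.
\]
The adjoint is $\cE^*Z'-Z\cE^*$, and the same argument applies to it.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:one}}

Let $U=FVF$. This is a contraction with $U\Omega=\Omega'$. It does not act on the cells, so
\[
C=Z'U-UZ=[Z',F]VF+F(Z'V-VZ)F+FV[Z,F].
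\]
The range of $F$ is supported on $W<K$. Lemmas~\ref{lem:W}(a) and~\ref{lem:V} therefore give
\[
\|C\psi\|=O(k^{-1/2}\log^7k)\big(\|W\psi\|+\|WVF\psi\|+M^{-1/2}\|\psi\|\big).
\]
On the other hand $1-F^2\succeq W^2/K^2$. Applying this to each of the two factors $F$ in $U$ gives
\[
\|\psi\|^2-\|U\psi\|^2\ge K^{-2}\big(\|W\psi\|^2+\|WVF\psi\|^2\big).
\]
Hence $\|C\psi\|=O(Kk^{-1/2}\log^7k)\,|\psi|_U$, as required. The bound on $C^*$ follows in the same way from $U^*=FV^*F$.\qed

\section{Many fields}\label{sec:many}

Fix $a$ and drop it from the notation. For $x\in\{1,-1\}$, the event $h(a)=x$ is the projector
\[
\Pi^x=\sum_{i=1}^M(\pi^\bot)^{\otimes(i-1)}\otimes\pi^x\otimes(\pi^\bot)^{\otimes(M-i)}
\]
on $\cH^{\otimes M}$. Define $\Pi'^x$ on $\cH'^{\otimes M}$ in the same way.

\begin{lemma}\label{lem:tensor}
$\|\Pi'^xU^{\otimes M}-U^{\otimes M}\Pi^x\|=O(\eta)$.
\end{lemma}

\begin{proof}
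For $z\in\C$ let $T=\pi^\bot+z\pi^x$ and $T'=\pi'^\bot+z\pi'^x$, and put $A=UT$ and $A'=T'U$. The operator in the lemma is the coefficient of $z$ in $A'^{\otimes M}-A^{\otimes M}$. By Cauchy's formula, it suffices to bound the norm of this difference by $O(\eta)$ when $|z|=1/2$. For such $z$, both $A$ and $A'$ are contractions.

Write $\bar\pi=1-\pi^\bot$ and $\bar\pi'=1-\pi'^\bot$. We have
\[
\tfrac34\|\bar\pi\psi\|^2\le\|\psi\|^2-\|T\psi\|^2\le|\psi|_A^2\qquad\text{and}\qquad|T\psi|_U\le|\psi|_A.
\]
Also $\|\psi-T\psi\|\le\frac32\|\bar\pi\psi\|$ and $|\cdot|_U\le\sqrt2\|\cdot\|$. So both $\|\bar\pi\psi\|$ and $|\psi|_U$ are $O(|\psi|_A)$. In the same way $\|\bar\pi'\varphi\|$ and $|\varphi|_{U^*}$ are $O(|\varphi|_{A'^*})$, and hence so is $|\pi'^\bot\varphi|_{U^*}$.

Let $\Gamma=A'-A$. By Proposition~\ref{prop:one}, $\|\Gamma\psi\|\le2\eta|\psi|_U$ and $\|\Gamma^*\varphi\|\le2\eta|\varphi|_{U^*}$. Moreover $\pi'^\bot\Gamma\pi^\bot=0$, so $\Gamma=\bar\pi'\Gamma+\pi'^\bot\Gamma\bar\pi$. Therefore
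\[
|\langle\varphi,\Gamma\psi\rangle|\le2\eta\|\bar\pi'\varphi\|\,|\psi|_U+2\eta\,|\pi'^\bot\varphi|_{U^*}\|\bar\pi\psi\|=O(\eta)\,|\varphi|_{A'^*}\,|\psi|_A.
\]
Equivalently, $\Gamma=(1+\frac1M-A'A'^*)^{1/2}\,\Gamma_0\,(1+\frac1M-A^*A)^{1/2}$ with $\|\Gamma_0\|=O(\eta)$. This factorization is preserved by tensoring with an identity.

Now telescope:
\[
A'^{\otimes M}-A^{\otimes M}=\sum_{i=1}^MA^{\otimes(i-1)}\otimes\Gamma\otimes A'^{\otimes(M-i)}.
\]
Take unit vectors $\psi$ and $\varphi$. Let $\psi_i$ be $\psi$ with $A$ applied to the first $i$ factors, and let $\varphi_i$ be $\varphi$ with $A'^*$ applied to the last $M-i$ factors. The $i$th term contributes at most
\[
O(\eta)\Big(\|\psi_{i-1}\|^2-\|\psi_i\|^2+\tfrac1M\Big)^{1/2}\Big(\|\varphi_i\|^2-\|\varphi_{i-1}\|^2+\tfrac1M\Big)^{1/2}
\]
to the inner product. Each bracket sums over $i$ to at most $2$, so Cauchy--Schwarz completes the proof.
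\end{proof}

\section{Putting the pieces together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:range}, part 2]
Consider a quantum algorithm that makes $q$ queries to $h$, with all measurements deferred to the end. Let $\Psi_j$ be its joint state with the purified oracle after $j$ queries when $h\sim\Dyes$, and let $\Psi'_j$ be the state when $h\sim\Dno$. The oracle's register starts in $\Omega^{\otimes M}$ and $\Omega'^{\otimes M}$ respectively, so $\Psi'_0=U^{\otimes M}\Psi_0$.

With $\omega$ denoting the cyclic shift of the answer register, a query for $\Dyes$ is
\[
\mathcal O=\sum_a\ket a\bra a\otimes\Big(1+(\omega-1)\otimes\Pi_a^{1}+(\omega^{-1}-1)\otimes\Pi_a^{-1}\Big).
\]
The query $\mathcal O'$ for $\Dno$ is the same with $\Pi'$ in place of $\Pi$. Lemma~\ref{lem:tensor} gives $\|\mathcal O'U^{\otimes M}-U^{\otimes M}\mathcal O\|=O(\eta)$, and likewise for inverse and controlled queries. The algorithm's own unitaries commute with $U^{\otimes M}$. By induction,
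\[
\|\Psi'_q-U^{\otimes M}\Psi_q\|=O(q\eta).
\]
Let $P_{\rm rej}$ project onto rejection. It acts only on the algorithm's registers, and $U^{\otimes M}$ is a contraction, so
\[
\|P_{\rm rej}\Psi'_q\|\le\|P_{\rm rej}\Psi_q\|+O(q\eta).
\]
Thus the rejection probability under $\Dno$ exceeds that under $\Dyes$ by $O(q\eta)$.

By Lemma~\ref{lem:dist} and Corollary~\ref{cor:red}, there is an absolute constant $\kappa>0$ such that a $q$-query quantum $\kappa$-tester for monotonicity achieves a gap of $\kappa/4$ with $O(q)$ queries. Hence $q=\Omega(1/\eta)=\Omega(k^{1/4}/\log^7k)$. Since $k=\Theta(d)$, this proves part 2 of Theorem~\ref{thm:range}. The case $r=2$ is Theorem~\ref{thm:main}.
\end{proof}

We do not know whether this analysis of $\Dyes$ and $\Dno$ is tight. Lemma~\ref{lem:V} charges each query for the whole spread of the particles, rather than for the amount by which the query increases it. An analysis that paid only for the increase would give $\tilde\Omega(n^{1/4})$ and match~\cite{BB15}.

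\end{document}
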